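\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\As}{\mathscr{A}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title[Type II blowup for the harmonic map heat flow]{Classification and nonradial stability of type II blowup for the 7 dimensional harmonic map heat flow}
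\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite time singularities of the harmonic map heat flow from $\R^d$ to $\Sp^d$, $d\ge7$. We prove that every 1-corotational blowup concentrates exactly one copy of the stationary solution $Q$, at one of a discrete list of speeds indexed by an integer $\ell\ge1$, and that $\ell=1$ on an open and dense subset of the blowup data. For $d=7$ this generic speed is
$$\lambda(t)=\frac{\kappa\sqrt{T-t}}{s+(5-6\log2)\log s+s_*+o(1)},\qquad s=|\log(T-t)|,$$
where $\kappa$ is universal and only $s_*$ depends on the data. We also prove that this 7 dimensional blowup is stable under perturbations with no symmetry.
\end{abstract}

\maketitle

\section{Introduction.}

A map $\Phi:\R^d\times[0,T)\to\Sp^d\subset\R^{d+1}$ evolves by the harmonic map heat flow of Eells and Sampson \cite{ES} if
\begin{equation}\label{eq:Phi}
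\p_t\Phi=\Delta\Phi+|\nabla\Phi|^2\Phi,\qquad \Phi(0)=\Phi_0.
\end{equation}
This equation is locally well posed for Lipschitz data, with continuous dependence in $W^{1,\infty}$. Solutions are smooth for $t>0$, and $\|\nabla\Phi(t)\|_{L^\infty}\to\infty$ if the maximal time $T$ is finite. The blowup is of type I if $\sqrt{T-t}\,\|\nabla\Phi(t)\|_{L^\infty}$ stays bounded, and of type II otherwise. For 1-corotational maps $\Phi=(\cos u,\frac{x}{|x|}\sin u)$, with $u=u(|x|,t)$, the flow reads
\begin{equation}\label{eq:u}
\p_tu=\p_r^2u+\frac{d-1}{r}\p_ru-\frac{d-1}{2r^2}\sin 2u,\qquad u(0,t)=0.
\end{equation}
We take data in $X=\{u_0\in W^{1,\infty}(0,\infty):u_0(0)=0\}$, with no restriction on their range. We denote by $Q$ the stationary solution of \eqref{eq:u} with $Q'(0)=1$, and by $\Qb$ the corresponding harmonic map.

For $d=2$, Rapha\"el and Schweyer \cite{RS} constructed solutions with quantized type II rates, and D\'avila, del Pino and Wei \cite{DPW} constructed blowup without symmetry. The dynamics in higher equivariance classes was classified in \cite{KM,JeK}. For $3\le d\le6$ there are self-similar blowup solutions \cite{Fan}, one of which is stable in the corotational class \cite{BDS,AKS}.

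For $d\ge7$, Bizo\'n and Wasserman \cite{BW} showed that \eqref{eq:u} has no smooth nontrivial shrinker. In these dimensions $Q=\frac\pi2-(a_0+o(1))r^{-\gamma}$ at infinity, where $a_0>0$ and
$$\gamma=\tfrac12\big(d-2-\sqrt{d^2-8d+8}\big)\in(1,2].$$
Biernat \cite{Bi} formally derived solutions $u\approx Q(r/\lambda(t))$ with $\lambda\sim(T-t)^{\ell/\gamma}$, $\ell\ge1$. The exception is $(d,\ell)=(7,1)$, where he found $\lambda\sim C\sqrt{T-t}/|\log(T-t)|$ with a universal constant. He also predicted that $\ell=1$ is the generic case. Solutions with the power rates were constructed by Biernat and Seki \cite{BS1} and by Ghoul, Ibrahim and Nguyen \cite{GIN}, who proved their stability in codimension $\ell-1$. For $d=7$, Ghoul \cite{Gh} obtained the logarithmic rate for an open set of corotational data near $Q$ in a high order Sobolev space; see also \cite{BS2}. All these results concern well prepared corotational data.

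We show that the predicted list of rates is complete, that its first member is generic, and that for $d=7$ the stability of this member does not depend on the symmetry. When $d=7$ we have $Q=\frac\pi2-a_0r^{-2}+a_1r^{-3}+O(r^{-6})$ with $a_1>0$, and we set
\begin{equation}\label{eq:kappa}
\kappa=\frac{8\sqrt\pi\,a_0}{3a_1}.
\end{equation}

\begin{theorem}[Classification of corotational blowup]\label{th:1}
Let $d\ge7$ and $u_0\in X$, and assume that the solution of \eqref{eq:u} blows up at $T<\infty$. Set $\lambda(t)=1/|\p_ru(0,t)|$ for $t$ near $T$. There is a sign $\iota=\pm1$ such that $u(\lambda(t)\,\cdot,t)\to\iota Q$ in $C^\infty_{loc}([0,\infty))$ and
\begin{equation}\label{eq:profile}
u(r,t)-\iota\,Q\big(r/\lambda(t)\big)\to0\quad\text{as }(r,t)\to(0,T).
\end{equation}
Moreover, there is an integer $\ell\ge1$, at most equal to the number of sign changes of $u_0-\iota\frac\pi2$, such that:

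\noindent$(i)$ if $(d,\ell)\ne(7,1)$, then $\lambda(t)=(c+o(1))(T-t)^{\ell/\gamma}$ for some $c>0$;

\noindent$(ii)$ if $(d,\ell)=(7,1)$, then for some $s_*\in\R$,
\begin{equation}\label{eq:law}
\lambda(t)=\frac{\kappa\sqrt{T-t}}{s+(5-6\log2)\log s+s_*+o(1)},\qquad s=|\log(T-t)|.
\end{equation}
\end{theorem}

Let $\Bc\subset X$ be the set of data which blow up in finite time, and let $\Bc_1$ be the subset where $\ell=1$.

\begin{theorem}[Genericity of the first rate]\label{th:2}
Let $d\ge7$.

\noindent$(i)$ $\Bc_1$ is open in $X$, and the blowup time is continuous on $\Bc_1$.

\noindent$(ii)$ If $u_0\in\Bc$ has sign $\iota$, then $u_0+\iota h\in\Bc_1$ for all sufficiently small $h\in X$ with $h\ge0$, $h\not\equiv0$. In particular $\Bc_1$ is dense in $\Bc$.

\noindent$(iii)$ If $u_0\in X$ and $\liminf_{r\to\infty}u_0>\frac\pi2$, then $u_0\in\Bc$. If in addition $u_0\ge0$ and $u_0-\frac\pi2$ changes sign once, then $u_0\in\Bc_1$.
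\end{theorem}

\begin{theorem}[Stability without symmetry]\label{th:3}
Let $d=7$, and let $U$ be the solution of \eqref{eq:Phi} associated with any $u_0\in\Bc_1$. If $\Phi_0:\R^7\to\Sp^7$ is close enough to $U(0)$ in $W^{1,\infty}$, then the solution $\Phi$ of \eqref{eq:Phi} blows up at a finite time $T$ and at exactly one point $a$. The scale $\lambda(t)=\sqrt7/|\nabla\Phi(a,t)|$ obeys \eqref{eq:law}, and for some $R\in O(8)$,
$$\Phi(a+\lambda(t)\,\cdot,t)\to R\,\Qb\ \text{ in }C^1_{loc}(\R^7),\qquad \lambda(t)\|\nabla\Phi(t)\|_{L^\infty}\to\|\nabla\Qb\|_{L^\infty}.$$
\end{theorem}

\begin{remark}
The datum $u_0=2\arctan r$ satisfies the assumptions of Theorem \ref{th:2}$(iii)$. Thus the inverse stereographic projection $\R^7\to\Sp^7$, and every map close to it, blows up with the law \eqref{eq:law}.
\end{remark}

\begin{remark}
In \cite{Bi,Gh} the logarithmic rate is written with a relative error $O(1/s)$. Since $5-6\log2\ne0$, the relative error is in fact of the exact order $\log s/s$. The same holds for any other scale parameter equal to $\lambda(1+O(1/s))$. Our proofs use no result of \cite{Gh}.
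\end{remark}

\begin{remark}
For the semilinear heat equation above the Joseph--Lundgren exponent, the analogous solutions are due to Herrero and Vel\'azquez \cite{HV}, and to Collot \cite{Co} in the nonradial case. Radial type II rates were classified, under additional assumptions, by Matano \cite{Ma} and Mizoguchi \cite{Mi} by a different method based on braid groups. We do not classify singularities of \eqref{eq:Phi} without symmetry, and we do not prove Theorem \ref{th:3} for $d\ge8$. Its proof uses the fact that $\lambda/\sqrt{T-t}$ is only logarithmically small.
\end{remark}

\noindent- \textbf{Notation.} We write $\Lambda=r\p_r$, $\Delta_m=\p_r^2+\frac{m-1}r\p_r$ and $D=d-2\gamma\ge3$. Note that $\gamma=2$ only for $d=7$, and then $D=3$. We set
$$v=\tfrac\pi2-u,\qquad V=\tfrac\pi2-Q,\qquad \nf(v)=v-\tfrac12\sin2v,\qquad \Nc(v)=\frac{d-1}{r^2}\nf(v).$$
Then \eqref{eq:u} becomes
\begin{equation}\label{eq:v}
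\p_tv=\Hs v-\Nc(v),\qquad \Hs=\Delta_d+\frac{d-1}{r^2}=r^{-\gamma}\Delta_D\,r^\gamma .
\end{equation}
In the variables $y=r/\sqrt{T-t}$, $s=-\log(T-t)$, the function $w(y,s)=v(r,t)$ solves
\begin{equation}\label{eq:w}
\p_sw=\As w-\Nc(w),\qquad \As=\Hs-\tfrac12\Lambda,
\end{equation}
where all operators now act in $y$. We abbreviate $\int f=\int_0^\infty f\,y^{d-1}e^{-y^2/4}dy$. The symbols $\ip{\cdot}{\cdot}$, $\|\cdot\|$, $L^2$ and $H^1$ refer to this measure. Finally, $\omega(y)=y^{-\gamma}e^{y^2/32}$.

\medskip
\noindent- \textbf{Strategy of the proof.} We linearize at the singular equator map $u=\frac\pi2$ and do not use the spectral theory of $Q$.

\noindent$(i)$ \emph{Matching by comparison.} The distance between two solutions of \eqref{eq:v} is a subsolution of $\p_t-\Hs$. Comparisons of this kind are familiar for the semilinear heat equation, see \cite{PY}. Combined with an explicit barrier at the origin, they make the matching condition of \cite{HV,Bi} rigorous for all solutions close to the equator.

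\noindent$(ii)$ \emph{Frequency.} Struwe's monotonicity formula \cite{St} gives $w\to0$. A nonlinear version of the parabolic frequency of Poon \cite{Po} turns out to be almost monotone. This excludes superexponential decay and selects one eigenfunction of $\As$.

\noindent$(iii)$ \emph{The neutral mode.} For $(d,\ell)=(7,1)$ the eigenvalue vanishes. The bubble then acts on $w$ as a point source, and the regular part of the associated Green function produces the term $\log s$.

\noindent$(iv)$ \emph{Genericity.} A one-sided perturbation excites only the ground state of $\As$. This idea goes back to \cite{HS}; see \cite{MM,CCMS} for parabolic versions. Here it turns a zero of order $\ell$ of a caloric polynomial into a simple zero.

\noindent$(v)$ \emph{Nonradial perturbations.} For $d=7$, all nondecaying Jacobi fields of the equator map come from symmetries acting on $U$. We use this to run an improvement argument in the manner of Allard and Almgren \cite{AA}. Its geometric gain absorbs the powers of $|\log(T-t)|$ lost at the bubble.

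\medskip
Section \ref{sec:2} contains the comparison and matching estimates. Theorem \ref{th:1} is proved in Sections \ref{sec:3} and \ref{sec:4}, Theorem \ref{th:2} in Section \ref{sec:5} and Theorem \ref{th:3} in Section \ref{sec:6}. The Green function is computed in the appendix.

\section{Solutions close to the equator map.}\label{sec:2}

In this section we show that the linear flow of $\Hs$ determines the sign and the size of the bubble.

\subsection{The stationary solution and the linearized operator.}

\begin{lemma}[Properties of $Q$]\label{lem:Q}
$(i)$ $Q$ increases from $0$ to $\frac\pi2$, and $r^\gamma V(r)\to a_0>0$ as $r\to\infty$.

\noindent$(ii)$ If $d=7$, then $|\nabla\Qb|^2\le6/r^2$, and $V=a_0r^{-2}-a_1r^{-3}+V_*$ with
\begin{equation}\label{eq:Vstar}
a_1=6\int_0^\infty r^2\nf(V)\,dr>0,\qquad |V_*|+|\Lambda V_*|\lesssim r^{-3}(1+r)^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
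Part $(i)$ is proved in the appendix of \cite{Bi}. Let $d=7$. The function $h=2\cos Q-\Lambda Q$ is positive near $0$, and at a zero of $h$ we would have $\Lambda h=10\cos Q(1-\sin Q)>0$. Hence $h>0$, and $r^2|\nabla\Qb|^2=(\Lambda Q)^2+6\sin^2Q\le6$. Next, $(r^3V)''=6r\,\nf(V)$, with $0<\nf(V)\lesssim(1+r)^{-6}$. Two integrations from $0$ give the expansion, with $V_*=6r^{-3}\int_r^\infty(\xi-r)\xi\,\nf(V)\,d\xi$.
\end{proof}

Let $\beta=\frac{d-2}2$, so that $\beta>2$ and $\beta^2\ge d-1+\frac14$. Expanding $\int(h'+\beta h/y)^2\ge0$ gives the Hardy inequality
\begin{equation}\label{eq:Hardy}
-\ip{\As h}{h}=\int\Big(h'^2-\frac{d-1}{y^2}h^2\Big)\ge c\big(\|h'\|^2+\|h/y\|^2\big)-C\|h\|^2,\qquad h\in H^1.
\end{equation}
We realize $\As$ as the self-adjoint operator with form domain $H^1$. The Laguerre polynomials provide an orthogonal basis of eigenfunctions:
$$\As\phi_n=\Big(\frac\gamma2-n\Big)\phi_n,\qquad \phi_n(y)=y^{-\gamma}\,\frac{L_n^{(D/2-1)}(y^2/4)}{L_n^{(D/2-1)}(0)},\qquad n\ge0.$$
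The function $\phi_n$ changes sign exactly $n$ times. We have $\phi_0=y^{-\gamma}$ and $\phi_1=y^{-\gamma}(1-\frac{y^2}{2D})$. In the original variables, $\phi_n$ corresponds to the polynomial solution of $\p_tP=\Delta_DP$ given by
\begin{equation}\label{eq:Pn}
P_n(r,t)=(-t)^{n-\gamma/2}r^\gamma\phi_n\big(r/\sqrt{-t}\big),\qquad P_n(0,t)=(-t)^n.
\end{equation}

\subsection{Comparison estimates.}
Comparison with the constants $k\pi$ gives $|u|\le M$, where $M$ depends only on $\|u_0\|_{L^\infty}$. By interior regularity, a solution defined from time $t_0$ on satisfies
\begin{equation}\label{eq:int}
|\p_r^j\p_t^iu|\le C_{i,j}(M)\min\big(r,\sqrt{t-t_0}\big)^{-j-2i}.
\end{equation}
In particular, blowup can only occur at $r=0$.

For real $m>2$, the function $r^{2-m}$ is a barrier at the origin. The maximum principle for $\p_t-\Delta_m$ on $\{r>0\}$ therefore holds in the class $O(e^{Cr^2})$, with no boundary condition at $r=0$. The Bessel kernel of $e^{t\Delta_m}$, relative to $\xi^{m-1}d\xi$, is at most $Ct^{-m/2}e^{-(r-\xi)^2/4t}$.

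Let $v_1,v_2$ be bounded solutions of \eqref{eq:v} on $\{r>0\}$, and let $z=|v_1-v_2|$ or $z=(v_1-v_2)_+$. Since $\nf$ is nondecreasing, Kato's inequality gives $\p_tz\le\Hs z$. Hence
\begin{equation}\label{eq:Kato}
r^\gamma z(t)\le e^{(t-t')\Delta_D}\big(r^\gamma z(t')\big),\qquad t'<t.
\end{equation}
We may take $v_2=0$ or $v_2=\pm V(r/\lambda)$, with $\lambda$ constant.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $0<b<\beta$, $K\ge0$ and $t_1\le0$. Let $z\ge0$ be continuous on $(\R^d\setminus\{0\})\times[-1,t_1]$, with $|x|^bz$ bounded by a polynomial, and assume that
$$\p_tz\le\Delta z+\big(b(d-2-b)|x|^{-2}+K\big)z$$
in the weak sense. Then, for $\eta>0$ and $-1+\eta\le t\le t_1$,
$$z(x,t)\le C(d,b,K,\eta)\,|x|^{-b}e^{|x|^2/3}\Big(\int_{\R^d}z(x',-1)^2e^{-|x'|^2/4}dx'\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\bar z$ be the spherical mean of $z$. Then $e^{-Kt}r^b\bar z$ is a subsolution of $\p_t-\Delta_{d-2b}$, and $d-2b>2$. We apply the maximum principle, the kernel bound and the Cauchy--Schwarz inequality. The elapsed time lies in $[\eta,1]$, and $-\frac12(r-\xi)^2+\frac14\xi^2=\frac12r^2-\frac14(\xi-2r)^2$. This yields the estimate for $\bar z$, with $(1+r)^de^{r^2/4}$ in place of $e^{r^2/3}$. We conclude with the local $L^1$--$L^\infty$ estimate for subsolutions, on backward cylinders of radius $c(\eta)\min(|x|,1)$.
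\end{proof}

In self-similar variables, the case $b=\gamma$ shows that a radial subsolution $z\ge0$ of $\p_s-\As$ in this class satisfies
\begin{equation}\label{eq:smooth}
z(y,s)\le C\|z(s-3)\|\,\omega(y).
\end{equation}

\begin{lemma}[One-sided regularity]\label{lem:reg}
For every $M$ there is $\eta>0$ with the following property. Let $u$ be a smooth solution of \eqref{eq:u} on $[0,1]\times[-1,0)$ with $|u|\le M$.

\noindent$(i)$ Fix $k\in\mathbb Z$ and a sign. If $\pm(u-k\pi)\le\frac\pi4$ on $[\eta,1]\times[-1,0)$, then the same inequality holds on $[0,1]\times[-\frac12,0)$.

\noindent$(ii)$ If $|u|\le\frac\pi4$ on $[\eta,1]\times[-1,0)$, then every derivative of $\Phi$ is bounded on $B_{1/2}\times[-\frac14,0)$ by a constant independent of $u$.
\end{lemma}

\begin{proof}
$(i)$ By symmetry we treat the sign $+$. Let
$$\bar u=k\pi+\frac\pi4+Z,\qquad Z=\Big(\frac{(-\frac12-t)_+}{2\beta r^2}\Big)^{\beta/2}.$$
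We have $r^2\p_tZ=-\frac14Z^{1-2/\beta}\ge-\frac14(1+Z)$, $r^2\Delta_dZ=-\beta^2Z$ and $\sin2\bar u\ge1-2Z$. Therefore
$$r^2(\p_t\bar u-\Delta_d\bar u)+\frac{d-1}2\sin2\bar u\ge-\frac{1+Z}4+\big(\beta^2-(d-1)\big)Z+\frac{d-1}2>0.$$
Choose $\eta$ with $Z(\eta,-1)\ge2M$, and note that $k\pi+\frac\pi4\ge-M$. Then $(u-\bar u)_+$ is a bounded subsolution of $\p_t-\Hs$ which vanishes at $t=-1$ and at $r=1$. So it vanishes identically, and $Z=0$ for $t\ge-\frac12$.

$(ii)$ By $(i)$, $h=\cos u-\frac12\ge\frac15$ for $t\ge-\frac12$. What remains is the classical estimate for maps into a hemisphere. For any solution of \eqref{eq:Phi}, $f=|\nabla\Phi|$ satisfies the Bochner inequality
\begin{equation}\label{eq:Boch}
\p_tf-\Delta f\le f^3.
\end{equation}
Since $(\p_t-\Delta)h=f^2(h+\frac12)$, the quotient $G=f/h$ satisfies
$$(\p_t-\Delta)G\le2\nabla\log h\cdot\nabla G-\tfrac1{10}G^3,\qquad|\nabla\log h|\le G.$$
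Let $\chi$ be a parabolic cutoff. At a positive maximum of $\chi G$ we get $(\chi G)^2\le C(1+\chi G)$. This bounds $f$, and higher derivatives follow from parabolic regularity.
\end{proof}

\subsection{Matching.}
We consider a sequence of solutions $u_k$ of \eqref{eq:u}, with maximal intervals $[-1,T_k)$, and positive numbers $\delta_k\to0$ such that
\begin{equation}\label{eq:hyp}
|u_k|\le M,\qquad|v_k(\cdot,-1)|\le C\delta_k\,\omega,\qquad v_k(\cdot,-1)/\delta_k\to h\ \text{ in }C_{loc}(0,\infty).
\end{equation}
We set $F(t)=e^{(t+1)\Delta_D}(r^\gamma h)$. This is a smooth function of $(r^2,t)$ for $-1<t\le1$.

\begin{proposition}[Matching]\label{prop:match}
Assume \eqref{eq:hyp}. Let $t_k<T_k$ with $t_k\to t_*\in(-1,1)$, and put $c=F(0,t_*)$.

\noindent$(i)$ The function $r^\gamma v_k/\delta_k-F$ and its $r$-derivative tend to $0$ uniformly on $J\times[-1+\eta,t_k]$, for every compact $J\subset(0,\infty)$ and every $\eta>0$.

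\noindent$(ii)$ $c\ge0$.

\noindent$(iii)$ If $c>0$ and $\lambda_k=(c\delta_k/a_0)^{1/\gamma}$, then $\Phi_k(\lambda_k\,\cdot,t_k)\to\Qb$ in $C^\infty_{loc}(\R^d)$. Moreover, there is $r_1>0$ such that $v_k(\cdot,t_k)>0$ on $[0,r_1]$ for large $k$.

\noindent$(iv)$ If $T_k\to t_*$, then $c=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:Kato}, $f_k=r^\gamma v_k/\delta_k$ satisfies $|f_k|\le Ce^{r^2/24}$ for $t\le t_k$. Hence $\p_tf_k=\Delta_Df_k+o(1)$ locally in $\{r>0\}$. Parabolic estimates give compactness up to the final time. Every limit solves the heat equation with datum $r^\gamma h$, so it equals $F$ by the maximum principle. This proves $(i)$.

Assume $c\ne0$. Let $\sigma$ be its sign, and let $\lambda_k=(|c|\delta_k/a_0)^{1/\gamma}$. The functions
$$z_k=\delta_k^{-1}r^\gamma\big|v_k-\sigma V(r/\lambda_k)\big|$$
are bounded by $Ce^{r^2/24}$. For fixed $t'\in(-1,t_*)$, we have $z_k(t')\to|F(t')-c|$ pointwise. We apply \eqref{eq:Kato} from time $t'$, let $k\to\infty$ by dominated convergence, and then let $t'\to t_*$. This gives
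\begin{equation}\label{eq:zk}
z_k(r,t)\le|F(r,t_*)-c|+o(1)\quad\text{uniformly for }r\le1,\ \ t_k-\lambda_k\le t\le t_k.
\end{equation}
Since $F(r,t_*)\to c$ as $r\to0$, it follows that
$$u_k(\lambda_k\xi,t_k+\lambda_k^2\tau)\to\tfrac\pi2-\sigma V(\xi)$$
locally uniformly on $(0,\infty)\times(-\infty,0]$. Let $Q(\xi_0)=\frac\pi8$, and use Lemma \ref{lem:reg} at the scale $\xi_0\lambda_k$.

If $\sigma=-1$, the limit is $\pi-Q$, and we obtain $u_k(0,t_k)\ge\frac{3\pi}4$. This is impossible, which proves $(ii)$.

If $\sigma=1$, we obtain uniform derivative bounds near $\xi=0$. With \eqref{eq:int}, they give the convergence in $(iii)$. In particular $v_k(\cdot,t_k)>0$ on $[0,\lambda_k]$. For $r\ge\lambda_k$, the quantity $\delta_k^{-1}r^\gamma V(r/\lambda_k)$ has a positive lower bound, so \eqref{eq:zk} gives positivity on $[\lambda_k,r_1]$ for small $r_1$.

Finally, if $c>0$, then $(iii)$ and \eqref{eq:int} give $\|\nabla\Phi_k(t_k)\|_{L^\infty}=O(\lambda_k^{-1})$. If $T_k\to t_*$, we can choose $t_k$ so close to $T_k$ that this fails. This proves $(iv)$.
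\end{proof}

We shall also use Sturm's theorem (see \cite{An}) in the following form. The number of sign changes of $v(\cdot,t)$ on $(0,\infty)$ is nonincreasing in $t$. The same holds on $(0,r_0)$ as long as $v(r_0,t)\ne0$. The singular coefficients cause no difficulty, because $v(0,t)=\frac\pi2$.

\section{Classification of the blowup rates.}\label{sec:3}

Here $u$ is an arbitrary solution with $u_0\in\Bc$. We prove all of Theorem \ref{th:1} except \eqref{eq:law}.

\subsection{Convergence to the equator.}
Equation \eqref{eq:w} is a gradient flow:
\begin{equation}\label{eq:E}
E=\int\Big(w_y^2-\frac{d-1}{y^2}\sin^2w\Big),\qquad E_s=-2\|w_s\|^2.
\end{equation}

\begin{proposition}[The tangent flow]\label{prop:tan}
There is $\iota=\pm1$ such that $u(\rho r,T+\rho^2t)\to\iota\frac\pi2$ as $\rho\to0$, uniformly on $J\times[-1,0)$ for every compact $J\subset(0,\infty)$. Moreover $|u-\iota\frac\pi2|\le\frac{3\pi}4$ near $(0,T)$.
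\end{proposition}

\begin{proof}
By \eqref{eq:int}, $|\p_y^jw|\le C_j\min(y,1)^{-j}$ for large $s$. So $E$ is bounded, and by \eqref{eq:E} every limit point $w_\infty$ of $w(s)$ in $C^\infty_{loc}(0,\infty)$ is a stationary solution of \eqref{eq:w}. The function $\psi=\Lambda w_\infty$ belongs to $H^1$ and is bounded near $0$. Differentiating the stationary equation gives
$$\As\psi-\frac{d-1}{y^2}(1-\cos2w_\infty)\psi=\psi.$$
Hence $\|\psi\|^2\le\ip{\As\psi}\psi\le\frac\gamma2\|\psi\|^2\le\|\psi\|^2$, and $\psi$ is a multiple of $\phi_0$. Since $\phi_0$ is unbounded, $\psi=0$. (For smooth profiles this recovers \cite{BW}.) All limit points are thus constants in $\frac\pi2\mathbb Z$, and there is only one because $w(1,s)$ is continuous. The bound $|\p_tu|\lesssim r^{-2}$ near the origin extends the convergence of $u(\rho r,T+\rho^2t)$ to $J\times[-1,0)$.

If the limit of $u$ is $k\pi$, Lemma \ref{lem:reg} shows that $k=0$ and that $\nabla\Phi$ stays bounded, a contradiction. So the limit is $k\pi+\frac\pi2$. Lemma \ref{lem:reg}$(i)$ then gives $k\pi-\frac\pi4\le u\le(k+1)\pi+\frac\pi4$ near $(0,T)$. Since $u(0,t)=0$, we have $k\in\{-1,0\}$.
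\end{proof}

Replacing $u$ by $-u$ if needed, we assume from now on that $\iota=1$. Then $\|w\|\to0$ and $E\to0$ by dominated convergence. In particular $E\ge0$.

\subsection{Monotonicity of the frequency.}

\begin{proposition}[The dominant mode]\label{prop:mode}
There is $\ell\ge1$ such that $\alpha(s)=\ip{w}{\phi_\ell}/\|\phi_\ell\|^2$ is positive for large $s$, and
\begin{equation}\label{eq:mode}
w/\alpha\to\phi_\ell\ \text{ in }L^2\cap C_{loc}(0,\infty),\qquad|w|\le C\alpha\,\omega,\qquad\alpha_s=\Big(\frac\gamma2-\ell\Big)\alpha+O(\alpha^{5/4}).
\end{equation}
Moreover $\Phi(\lambda(t)\,\cdot,t)\to\Qb$ in $C^\infty_{loc}(\R^d)$, and
\begin{equation}\label{eq:lamalpha}
\lambda(t)=(1+o(1))\sqrt{T-t}\,\big(\alpha(s)/a_0\big)^{1/\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: The frequency converges.} Let $I=\|w\|^2>0$ and $N=E/I\ge0$. We compute
$$-\tfrac12I_s=-\ip w{w_s}=E+\Rc,\qquad\Rc=\int\frac{d-1}{y^2}\sin w\,(\sin w-w\cos w).$$
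The integrand of $\Rc$ is $O(w^2/y^2)$, and it is nonnegative where $|w|\le\pi$. By Proposition \ref{prop:tan}, the latter holds for $y\le r_0e^{s/2}$, with some $r_0>0$, when $s$ is large. Thus $\Rc\ge-Ce^{-s}I$. By the Cauchy--Schwarz inequality, $I\|w_s\|^2\ge(E+\Rc)^2$, and so
$$N_s=\frac{-2I\|w_s\|^2+2E(E+\Rc)}{I^2}\le-\frac{2\Rc(E+\Rc)}{I^2}\le-\frac{2\Rc E}{I^2}\le Ce^{-s}N.$$
Therefore $N$ has a finite limit $N_\infty\ge0$.

\textbf{Step 2: The nonlinearity is of lower order.} Since $E\ge-\ip{\As w}w$, inequality \eqref{eq:Hardy} shows that $w/\|w\|$ is bounded in $H^1$ and that $|\Rc|\le CI$. Hence $|I_s|\le CI$, and \eqref{eq:smooth} gives $|w(s)|\le C\|w(s)\|\,\omega$. Now $\int y^{-2}\omega^{9/4}<\infty$, because $2+\frac94\gamma<d$. We also have $|\nf(w)|\lesssim|w|^{5/4}$ and $|\sin w(\sin w-w\cos w)|\lesssim|w|^{9/4}$. Consequently $\Rc=O(I^{9/8})$, which gives $I_s/I\to-2N_\infty$, and
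\begin{equation}\label{eq:modes}
\frac d{ds}\ip w{\phi_n}=\Big(\frac\gamma2-n\Big)\ip w{\phi_n}+O_n\big(\|w\|^{5/4}\big).
\end{equation}

\textbf{Step 3: Selection of the mode.} The bounded functions $c_n=\ip w{\phi_n}/\|w\|$ satisfy $c_n'=(\frac\gamma2-n+N_\infty)c_n+o(1)$. So $c_n\to0$ unless $N_\infty=n-\frac\gamma2$. The family $w/\|w\|$ is precompact in $L^2\cap C_{loc}(0,\infty)$. Hence $N_\infty=\ell-\frac\gamma2$ for some integer $\ell$, and $\ell\ge1$ since $N_\infty\ge0$. This gives \eqref{eq:mode}, up to the sign of $\alpha$.

\textbf{Step 4: The bubble.} Let $s_k\to\infty$ and $\rho_k=e^{-s_k/2}$. The solutions $u(\rho_kr,T+\rho_k^2t)$ satisfy \eqref{eq:hyp} with $\delta_k=|\alpha(s_k)|$ and $F=\operatorname{sgn}(\alpha)P_\ell$. We apply Proposition \ref{prop:match} with $t_k=-\frac12$. Part $(ii)$ gives $\alpha>0$. Part $(iii)$ gives the convergence to $\Qb$ and \eqref{eq:lamalpha}, because $\alpha(s_k+\log2)\sim2^{\gamma/2-\ell}\alpha(s_k)$.
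\end{proof}

We can now check \eqref{eq:profile}. Fix a large $K$. For $r\le K\lambda$ it follows from the convergence to $\Qb$. For $K\lambda\le r\le\sqrt{T-t}$, both $v$ and $V(r/\lambda)$ are $O(K^{-\gamma})$, by \eqref{eq:mode} and \eqref{eq:lamalpha}. For $r\ge\sqrt{T-t}$ we use Proposition \ref{prop:tan} with $\rho=r$.

By \eqref{eq:mode}, $v(\cdot,t)$ changes sign at least $\ell$ times for $t$ near $T$. By Sturm's theorem, so does $v(\cdot,0)$.

If $(d,\ell)\ne(7,1)$, then $\ell>\frac\gamma2$. The equation for $\alpha$ gives $\alpha\sim c\,e^{(\gamma/2-\ell)s}$ with $c>0$, and Theorem \ref{th:1}$(i)$ follows from \eqref{eq:lamalpha}.

\section{The logarithmic regime and end of the proof of Theorem \ref{th:1}.}\label{sec:4}

In this section $d=7$ and $\ell=1$. Then $\phi_1=y^{-2}-\frac16$, $\|\phi_1\|^2=\frac43\sqrt\pi$, and
\begin{equation}\label{eq:alpha}
\|\phi_1\|^2\alpha_s=-\ip{\Nc(w)}{\phi_1}=-6\int_0^\infty\nf(w)\Big(y^2-\frac{y^4}6\Big)e^{-y^2/4}dy.
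\end{equation}

\subsection{The approximate profile.}
The following lemma is proved in Appendix \ref{app}.

\begin{lemma}[Green function]\label{lem:Green}
There is a function $\Psi$ such that $y^3\Psi$ is smooth on $[0,\infty)$, $\Psi$ and $\Psi'$ grow at most polynomially at infinity, and
$$\As\Psi=\frac{\phi_1}{\|\phi_1\|^2}\ \text{ on }(0,\infty),\qquad\ip\Psi{\phi_1}=0,\qquad y^3\Psi=1+py+O(y^2),\quad p=\frac{6\log2-5}{4\sqrt\pi}.$$
\end{lemma}

For large $s$, let $\mu(s)$ be the small positive root of
\begin{equation}\label{eq:mu}
\alpha=a_0\mu^2+pa_1\mu^3.
\end{equation}
By Proposition \ref{prop:mode}, $w(\mu\xi,s)\to V(\xi)$ and $|\nf(w)|\lesssim\min(1,\mu^6y^{-6})e^{3y^2/32}$. Dominated convergence in the variable $\xi=y/\mu$ and \eqref{eq:Vstar} give $\ip{\Nc(w)}{\phi_1}\sim a_1\mu^3$. By \eqref{eq:alpha} and \eqref{eq:kappa},
\begin{equation}\label{eq:first}
\mu_s\sim-\mu^2/\kappa,\qquad\mu\sim\kappa/s.
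\end{equation}

To reach the next order we write $V_\mu=V(\cdot/\mu)$ and define
$$W=\alpha\phi_1-a_1\mu^3\Psi+V_*(y/\mu),\qquad q=w-W.$$
The choice \eqref{eq:mu} cancels the singular terms of $W-V_\mu$ of orders $y^{-3}$ and $y^{-2}$:
\begin{equation}\label{eq:WV}
W-V_\mu=-\frac\alpha6-a_1\mu^3\big(\Psi-y^{-3}-py^{-2}\big)=O\Big(\mu^2\,\frac{y+\mu}y\,(1+y)^C\Big).
\end{equation}
We use the inequality $|\nf(a)-\nf(a')|\lesssim\min(1,a^2+a'^2)|a-a'|$. With \eqref{eq:Vstar}, it yields
\begin{equation}\label{eq:err}
|\Nc(W)-\Nc(V_\mu)|+\big(|V_*|+|\Lambda V_*|\big)(y/\mu)\lesssim\frac{\mu^6(1+y)^C}{y^3(y+\mu)^3}.
\end{equation}
The integral of the right side against $|\phi_1|$ is $O(\mu^5)$. Since $\int_0^\infty\xi^4\nf(V)\,d\xi<\infty$, we deduce that
\begin{equation}\label{eq:proj}
\ip q{\phi_1}=O(\mu^5),\qquad\ip{\Nc(W)}{\phi_1}=a_1\mu^3+O(\mu^5).
\end{equation}
The functions $y^{-2}$ and $y^{-3}$ are annihilated by $\Hs$, so $\Hs[V_*(\cdot/\mu)]=\Nc(V_\mu)$. It follows that
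\begin{equation}\label{eq:q}
q_s=\As q-\Vc q-m\phi_1-\Ec,\qquad m=\alpha_s+\frac{a_1\mu^3}{\|\phi_1\|^2},
\end{equation}
where $\Vc q=\Nc(w)-\Nc(W)$ and
$$\Ec=-3a_1\mu^2\mu_s\Psi+\Big(\frac12-\frac{\mu_s}\mu\Big)(\Lambda V_*)(y/\mu)+\Nc(W)-\Nc(V_\mu).$$
From \eqref{eq:mode} and \eqref{eq:first}--\eqref{eq:err},
\begin{equation}\label{eq:VE}
0\le\Vc\lesssim\frac{\mu^4e^{y^2/16}}{y^2(y+\mu)^4},\qquad|\Ec|\lesssim\mu^{7/2}y^{-7/2}(1+y)^C.
\end{equation}
Direct integration gives
\begin{equation}\label{eq:norms}
\|y\Vc\omega\|\lesssim\mu^{1/2},\qquad\ip{\Vc\omega}{|\phi_1|}\lesssim\mu,\qquad\|y\Ec\|\lesssim\mu^{7/2}.
\end{equation}

\subsection{Control of the remainder.}
We denote by $h^\perp$ the part of $h$ orthogonal to $\phi_1$.

\begin{lemma}[Linear estimate]\label{lem:lin}
Let $h$ be an $H^1$ weak solution of $h_s=\As h+c(s)\phi_1+f$ for large $s$. If $\|h\|$ is bounded and $\|yf\|=O(s^{-j})$ with $j\ge0$, then $\|h^\perp\|=O(s^{-j})$.
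\end{lemma}

\begin{proof}
The function $x=\ip h{\phi_0}$ is a bounded solution of $x'=x+O(s^{-j})$, so $x=O(s^{-j})$. Let $h_-$ be the part of $h$ orthogonal to $\phi_0$ and $\phi_1$. The spectral gap and \eqref{eq:Hardy} give $-\ip{\As h_-}{h_-}\gtrsim\|h_-\|^2+\|h_-/y\|^2$. Hence $\frac d{ds}\|h_-\|^2\le-C^{-1}\|h_-\|^2+C\|yf\|^2$, and the claim follows.
\end{proof}

\begin{proposition}[Refined expansion]\label{prop:ref}
We have $|q|\lesssim s^{-7/2}\omega$ and $m=O(s^{-9/2})$. Moreover,
\begin{equation}\label{eq:gen}
w_s/\alpha_s\to\phi_1,\qquad\Lambda w/\alpha\to-2\phi_0\qquad\text{in }L^2.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $|q|\lesssim s^{-j}\omega$. This holds for $j=2$, by \eqref{eq:mode} and \eqref{eq:WV}. From \eqref{eq:alpha}, \eqref{eq:proj} and \eqref{eq:norms} we get
$$m=O(s^{-j-1}+s^{-5}).$$
At the origin $q=O(y^{-1})$ and $q_y=O(y^{-2})$, so $q$ is an $H^1$ weak solution of \eqref{eq:q}. Lemma \ref{lem:lin}, \eqref{eq:proj} and \eqref{eq:norms} give $\|q\|=O(s^{-j'})$, where $j'=\min(j+\frac12,\frac72)$.

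Since $\Vc\ge0$, we have $\p_s|q|\le\As|q|+|m\phi_1|+|\Ec|$. As $D=3$, the heat kernel of $\R^3$ gives
$$e^{\tau\As}\big(y^{-7/2}(1+y)^C\big)\lesssim\tau^{-3/4}\omega,\qquad0<\tau\le3.$$
Duhamel's formula on $[s-3,s]$ and \eqref{eq:smooth} now yield $|q|\lesssim s^{-j'}\omega$. After three iterations we reach $j=\frac72$, and then $m=O(s^{-9/2})$.

Next, $\psi=w_s$ solves $\psi_s=\As\psi-\Vc_1\psi$, where $\Vc_1=6y^{-2}(1-\cos2w)$ satisfies the same bounds as $\Vc$. By \eqref{eq:int}, $\|\psi\|$ is bounded. If $\|\psi\|=O(s^{-j})$, then $|\psi|\lesssim s^{-j}\omega$ by \eqref{eq:smooth}, and $\|\psi^\perp\|=O(s^{-j-1/2})$ by Lemma \ref{lem:lin}. We have $\psi=\alpha_s\phi_1+\psi^\perp$, and $\alpha_s$ is of exact order $s^{-3}$. Iteration gives $\|\psi^\perp\|=O(s^{-7/2})$, which proves the first limit in \eqref{eq:gen}.

Finally, \eqref{eq:mode} and interior estimates for \eqref{eq:v}, viewed as a linear equation, give $|\Lambda w|\lesssim\alpha y^{-2}e^{y^2/16}$. They also give $\Lambda w/\alpha\to\Lambda\phi_1=-2\phi_0$ pointwise. The second limit follows by dominated convergence.
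\end{proof}

\subsection{The modulation equation.}
The estimate $m=O(s^{-9/2})$ and \eqref{eq:mu} give
$$\Big(\frac\kappa{\mu^2}+\frac{4\sqrt\pi\,p}\mu\Big)\mu_s=-1+O(s^{-3/2}).$$
The error is integrable, and $\log\mu=\log\kappa-\log s+o(1)$. Therefore, for some $s_*$,
\begin{equation}\label{eq:mulaw}
\kappa/\mu=s+(5-6\log2)\log s+s_*+o(1).
\end{equation}

It remains to compare $\lambda$ with $\mu\sqrt{T-t}$. Fix $t$ near $T$, set $\lambda_*=\mu(s)\sqrt{T-t}$, and let
$$\tilde u(\xi,\tau)=u(\lambda_*\xi,t+\lambda_*^2\tau),\qquad0\le\xi\le1,\quad-1\le\tau\le0.$$
On this time interval $\mu\sqrt{T-t}$ varies by a factor $1+O(\mu^2)$. Proposition \ref{prop:ref} and \eqref{eq:WV} thus give $|\tilde u-Q|\lesssim\mu^{3/2}\xi^{-2}$. We also have $|\tilde u|\lesssim\xi$ by Proposition \ref{prop:mode}. The function $f=(\tilde u-Q)/\xi$ solves
$$f_\tau=\Delta_9f+\frac6{\xi^2}\,\frac{\nf(\tilde u)-\nf(Q)}{\tilde u-Q}\,f,$$
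which is a heat equation in $\R^9$ with a bounded potential. Its $L^1$ norm on the unit cylinder is $O(\mu^{3/2})$, so $f(0,0)=O(\mu^{3/2})$. This means that $\lambda=\lambda_*(1+O(s^{-3/2}))$. With \eqref{eq:mulaw}, we obtain \eqref{eq:law}, and Theorem \ref{th:1} is proved.\qed

\section{Genericity and proof of Theorem \ref{th:2}.}\label{sec:5}

Both openness and density reduce to the following statement.

\begin{lemma}[Transversal vanishing]\label{lem:trans}
Assume \eqref{eq:hyp} and $\liminf T_k>-1$. Suppose that, for some $t_*\in(-1,0]$,
$$F(0,t)>0\ \text{ on }(-1,t_*),\qquad F(0,t_*)=0,\qquad\p_tF(0,t_*)<0.$$
Then $T_k\to t_*$, and $u_k$ blows up with $\ell=1$ for large $k$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:match}$(ii)$ gives $\limsup T_k\le t_*$, and part $(iv)$ excludes any smaller limit point. Since $F$ solves the heat equation, there is $c>0$ with
$$F=c\Big(t_*-t-\frac{r^2}{2D}\Big)+O\big((|t-t_*|+r^2)^2\big).$$
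Fix a small $r_0$ and put $t'=t_*-\frac{r_0^2}{4D}$. Then $F(0,t')>0$, $\p_rF(\cdot,t')<0$ on $(0,r_0]$, and $F(r_0,\cdot)<0$ on $[t',t_*]$. By parts $(i)$ and $(iii)$ of Proposition \ref{prop:match}, for large $k$ the function $v_k(\cdot,t')$ changes sign exactly once on $(0,r_0)$, and $v_k(r_0,\cdot)<0$ on $[t',T_k)$. By Sturm's theorem, $v_k(\cdot,t)$ changes sign at most once on $(0,r_0)$ for all $t\in[t',T_k)$.

Lemma \ref{lem:reg}$(i)$ gives $u_k\ge-\frac\pi4$ near $(0,T_k)$, so $u_k$ has sign $\iota=1$. Then \eqref{eq:mode}, applied to $u_k$, forces $\ell=1$.
\end{proof}

In the next two subsections, $u$ is a blowup solution with $\iota=1$, and $u_k$ are the solutions with data $u_{0,k}\to u_0$ in $X$. Given $s_k\to\infty$, we rescale $u_k$ about $(0,T)$ by the factor $\rho_k=e^{-s_k/2}$, and we take $\delta_k=\alpha(s_k)$.

\subsection{Openness.}
Let $u_0\in\Bc_1$. By continuous dependence, we can let $s_k\to\infty$ so slowly that $u_k$ exists up to $T-\frac12\rho_k^2$ and $\|u_k-u\|_{L^\infty}=o(\delta_k)$ at time $T-\rho_k^2$. Since $\inf\omega>0$, the rescaled solutions satisfy \eqref{eq:hyp} with $F=P_1=-t-\frac{r^2}{2D}$. Lemma \ref{lem:trans}, with $t_*=0$, proves part $(i)$.

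\subsection{Density.}
Now let $\ell$ be arbitrary, and assume $u_{0,k}\ge u_0$, $u_{0,k}\not\equiv u_0$. It suffices to show that $u_{0,k}\in\Bc_1$ along a subsequence. Let $w_k$ denote $v_k$ in the self-similar variables of $u$. The function $z_k=w-w_k$ is positive by the strong maximum principle. Fix a large $s_0$, and define
$$s_k=\sup\big\{\sigma\ge s_0:\ w_k\text{ exists on }[s_0,\sigma+1]\text{ and }\|z_k\|\le\|w\|\text{ on }[s_0,\sigma]\big\}.$$
Continuous dependence gives $s_k\to\infty$.

We first show that $s_k$ is finite. Otherwise $w$ and $w_k$ both tend to $0$ as $s\to\infty$, locally uniformly on $(0,\infty)$. Then $\p_sz_k=(\As+o(1))z_k$ on every compact interval $J\subset(0,\infty)$. For $J$ large, the top Dirichlet eigenvalue of $\As$ on $J$ is close to $\frac\gamma2>0$. Comparison with its eigenfunction shows that $z_k$ grows exponentially, which is absurd.

Consider $z_k(s_k+\tau)/\delta_k$ for $\tau\le0$. By \eqref{eq:smooth}, \eqref{eq:mode} and interior estimates, a subsequence converges locally uniformly, and in $L^2$ for each $\tau$, to a limit $z$ satisfying
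$$z_\tau=\As z,\qquad0\le z\le Ce^{(\gamma/2-\ell)\tau}\omega\qquad(\tau\le0).$$
As in \eqref{eq:modes}, $\ip z{\phi_n}$ is a multiple of $e^{(\gamma/2-n)\tau}$. The upper bound eliminates all modes $n>\ell$. The highest remaining mode dominates as $\tau\to-\infty$, and $\phi_n$ changes sign if $n\ge1$. So $z(0)=c\,\phi_0$ with $c\ge0$. The rescaled solutions thus satisfy \eqref{eq:hyp} with
$$F=P_\ell-c,\qquad F(0,t)=(-t)^\ell-c,$$
and their maximal times satisfy $T_k\ge-e^{-1}$.

Suppose that $c=0$. Then $\|z_k(s_k)\|<\|w(s_k)\|$ for large $k$, so $T_k=-e^{-1}$ by the definition of $s_k$. This contradicts Proposition \ref{prop:match}$(iv)$. Hence $c>0$, and Proposition \ref{prop:match}$(ii)$ gives $c\le e^{-\ell}$. The zero $t_*=-c^{1/\ell}$ of $F(0,\cdot)$ is simple, and Lemma \ref{lem:trans} proves part $(ii)$.

\subsection{The blowup criterion.}
If $\liminf_{r\to\infty}u_0>\frac\pi2$, then $(v+V)_+$ has bounded support at $t=0$. Suppose that the solution is global. By \eqref{eq:Kato}, $(v+V)_+\lesssim r^{-\gamma}t^{-D/2}$. Thus $u\ge\pi-Q-o(1)$ as $t\to\infty$, locally uniformly in $r>0$. Lemma \ref{lem:reg}$(i)$ gives $u(0,t)\ge\frac{3\pi}4$ for large $t$, a contradiction. If $u_0\ge0$, then $u\ge0$ and $\iota=1$. The last assertion of part $(iii)$ then follows from the bound on $\ell$ in Theorem \ref{th:1}.\qed

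\section{The trapped regime and proof of Theorem \ref{th:3}.}\label{sec:6}

Let $d=7$ and let $U$ be as in Theorem \ref{th:3}. After a time translation and, if needed, a reflection of the target, $U$ blows up at $t=0$ with $\iota=1$. We show that a nearby solution, once corrected by a symmetry, approaches $U$ at a polynomial rate in $|t|$.

For small $\rho>0$ and $t<0$ we write
$$\Phi^\rho(x,t)=\Phi(\rho x,\rho^2t),\qquad\eps=\frac1{|\log\rho|},\qquad\varrho(x)=\min(1,|x|+\eps),$$
$$\|h\|_t^2=\int_{\R^7}|h(\sqrt{-t}\,y)|^2e^{-|y|^2/4}dy.$$
As $\rho\to0$, $U^\rho$ converges smoothly, away from $x=0$, to the equator map $U_\infty=(0,x/|x|)$. Uniformly for $x\in\R^7$ and $t$ in a compact subset of $(-\infty,0)$, we have
\begin{equation}\label{eq:U}
|\nabla U^\rho|\le\frac{\sqrt6+o(1)}{|x|}+o(1),\qquad|\nabla^j\p_t^iU^\rho|\lesssim\varrho^{-j-2i}.
\end{equation}
Indeed, the second bound follows from the convergence to $\Qb$, \eqref{eq:law} and \eqref{eq:int}. For the first, interpolation between \eqref{eq:profile} and \eqref{eq:int} shows that $\Lambda(u-Q(r/\lambda))\to0$ at the singular point. We then use Lemma \ref{lem:Q}$(ii)$ where $\rho|x|\le\sqrt\rho$, and \eqref{eq:int} elsewhere.

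\subsection{Linearization and symmetries.}
The linearization of \eqref{eq:Phi} at $U_\infty$ is
\begin{equation}\label{eq:Jac}
\p_t\Xi=\Delta\Xi+\frac6{|x|^2}\Xi+2(\nabla U_\infty\cdot\nabla\Xi)U_\infty,\qquad\Xi\cdot U_\infty=0.
\end{equation}
Let $e_0=(1,0,\dots,0)$. We denote by $\mathcal Y$ the space spanned by the solutions
$$AU_\infty\ \ (A\in\mathfrak{so}(8)),\qquad\p_iU_\infty\ \ (1\le i\le7),\qquad|x|^{-2}e_0,\qquad\phi_1\big(|x|/\sqrt{-t}\big)e_0.$$
We fix $b=\frac{12}5$, so that $b<\beta=\frac52$ and $b(5-b)>6$.

\begin{lemma}[Decay modulo $\mathcal Y$]\label{lem:Jac}
Let $-\frac18<t_1<0$. Let $\Xi$ solve \eqref{eq:Jac} for $x\ne0$ and $-\frac18\le t\le t_1$, with $|\Xi|\le C_0|x|^{-b}e^{|x|^2/3}$. Then there is $Y\in\mathcal Y$ such that
$$\|Y(-\tfrac18)\|_{-1/8}\le C_1C_0,\qquad\|\Xi(t)-Y(t)\|_t\le C_1C_0|t|^{1/3},$$
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
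In polar coordinates \eqref{eq:Jac} reads $\p_t\Xi=\Delta_7\Xi-r^{-2}\mathcal J\Xi$, where $\mathcal J$ is the Jacobi operator of the inclusion $\Sp^6\subset\Sp^7$. Its spectrum is classical \cite{Sm}.

On fields $fe_0$, we have $\mathcal J=-\Delta_{\Sp^6}-6$, with eigenvalues $k(k+5)-6$, $k\ge0$. On fields tangent to $\Sp^6$, $\mathcal J$ is the Hodge Laplacian minus $10$. Its eigenvalues are $k(k+5)-10$ on gradients and $(k+1)(k+4)-10$ on divergence free fields, with $k\ge1$.

For an eigenvalue $\nu$ of $\mathcal J$, let $\sigma$ be the larger root of $\sigma(\sigma+5)=\nu$. In self-similar variables, the corresponding radial operator has the complete system of eigenfunctions $y^\sigma L_n^{(\sigma+5/2)}(y^2/4)$, with eigenvalues $-\frac\sigma2-n$. The nonnegative eigenvalues are the following:
\begin{itemize}
\item $\nu=-6$, $\sigma=-2$, $n=0,1$, which gives the last two generators of $\mathcal Y$;
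\item $\nu=-4$, $\sigma=-1$, $n=0$, which gives the fields $\p_iU_\infty$;
\item $\nu=0$, $\sigma=0$, $n=0$, which gives the $7+21$ fields $AU_\infty$.
\end{itemize}
Every other $\nu$ is at least $4$, so that $\sigma>\frac23$. Hence all the remaining eigenvalues are at most $-\frac13$.

The eigenfunctions are $O(|y|^{-2})$ at the origin. Testing the equation against one of them, cut off at radius $\eta$, produces an error $O(\eta^{3-b})\to0$. So each coefficient of $\Xi$ evolves according to its eigenvalue. Since $\|\Xi(-\frac18)\|_{-1/8}\lesssim C_0$, Parseval's identity concludes the proof.
\end{proof}

For $g=(A,a,\tau,\nu)\in\mathfrak{so}(8)\times\R^7\times\R\times\R$, we define a symmetry of \eqref{eq:Phi} by
$$(S_g\Phi)(x,t)=e^A\,\Phi(e^\nu x+a,\,e^{2\nu}t+\tau),$$
and we denote its generator by $L_g=A+a\cdot\nabla+\tau\p_t+\nu(x\cdot\nabla+2t\p_t)$.

\begin{lemma}[The symmetries generate $\mathcal Y$]\label{lem:sym}
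Fix $t<0$. For every $Y\in\mathcal Y$ there are parameters $g_\rho$, with $|g_\rho|\le C(t)\eps^{-3}\|Y(t)\|_t$, such that $\|L_{g_\rho}U^\rho(t)-Y(t)\|_t\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
For rotations and space translations, this follows from \eqref{eq:U} and dominated convergence. Next, $U=(\sin v,\frac x{|x|}\cos v)$, and the derivative of this expression in $v$ is a unit vector which tends to $e_0$ as $v\to0$. With $s=-\log(-\rho^2t)$,
$$(r\p_r+2t\p_t)v^\rho=-2w_s,\qquad\p_tv^\rho=|t|^{-1}\big(w_s+\tfrac12\Lambda w\big).$$
By \eqref{eq:first}, $\alpha$ and $|\alpha_s|$ are comparable to $\eps^2$ and $\eps^3$. So \eqref{eq:gen} provides the last two generators.
\end{proof}

\subsection{The bootstrap.}

\begin{definition}[Trapped solutions]
We say that $\Phi$ is $(\rho,\delta)$-trapped if it solves \eqref{eq:Phi} on $[-\rho^2,-\frac12\rho^2]$ and
$$\|(\Phi^\rho-U^\rho)(-1)\|_{-1}\le\delta,\qquad|\nabla\Phi^\rho|\le|\nabla U^\rho|+\tfrac14\ \text{ on }\R^7\times[-1,-\tfrac12].$$
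\end{definition}

\begin{proposition}[Improvement]\label{prop:boot}
There are $\theta\in(0,\frac18]$ and $\rho_0,C>0$ with the following property. Let $\rho\le\rho_0$ and $0<\delta\le\eps^{11}$, let $\Phi$ be $(\rho,\delta)$-trapped, and set $\Xi=\Phi^\rho-U^\rho$.

\noindent$(i)$ $\Phi^\rho$ exists up to $t=-\frac14\theta^2$, and for $-\frac34\le t\le-\frac14\theta^2$,
\begin{equation}\label{eq:Xi}
|\nabla\Phi^\rho|\le|\nabla U^\rho|+\tfrac12,\qquad|\Xi|+\varrho|\nabla\Xi|\le C\delta\varrho^{-b}e^{|x|^2/2}.
\end{equation}

\noindent$(ii)$ There is $g$, with $|g|\le C\delta\eps^{-3}$, such that the solution $\tilde\Phi$ defined by $\tilde\Phi^\rho=S_g\Phi^\rho$ is $(\theta\rho,\frac12\delta)$-trapped.
\end{proposition}

\begin{proof}
We drop the superscript $\rho$. Steps 1 and 2 apply to any $\theta$, provided that $\rho_0$ is small depending on $\theta$.

\textbf{Step 1: Pointwise bounds.} Let $t_1\in[-\frac12,-\frac14\theta^2]$ be maximal such that $\Phi$ exists and $|\nabla\Phi|\le|\nabla U|+1$ on $[-1,t_1]$. The difference solves
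\begin{equation}\label{eq:diff}
(\p_t-\Delta)\Xi=|\nabla\Phi|^2\Phi-|\nabla U|^2U=|\nabla\Phi|^2\,\Xi+\big(\nabla(\Phi+U)\cdot\nabla\Xi\big)U.
\end{equation}
We have $\Xi\cdot\Phi=-\Xi\cdot U=\frac12|\Xi|^2$. This gives an inequality of the type used by J\"ager and Kaul \cite{JK}:
$$(\p_t-\Delta)|\Xi|\le\tfrac12\big(|\nabla\Phi|^2+|\nabla U|^2\big)|\Xi|\le\big(b(5-b)|x|^{-2}+K\big)|\Xi|.$$
Here $K$ is absolute, by \eqref{eq:U} and $b(5-b)>6$. Lemma \ref{lem:smooth} yields
\begin{equation}\label{eq:C0}
|\Xi|\le C_0\,\delta\,|x|^{-b}e^{|x|^2/3},\qquad-\tfrac78\le t\le t_1,
\end{equation}
where $C_0$ does not depend on $\theta$. The right side of \eqref{eq:diff} is linear in $(\Xi,\nabla\Xi)$, with coefficients $O(\varrho^{-2})$ and $O(\varrho^{-1})$. Interior $L^2$--$C^1$ estimates on cylinders of radius $\varrho/4$ then give the second bound in \eqref{eq:Xi} for $-\frac34\le t\le t_1$.

\textbf{Step 2: Closing the gradient bound.} For $|x|\le24$, Step 1 gives $|\nabla\Xi|\lesssim\delta\eps^{-b-1}=o(1)$. For $|x|\ge24$, \eqref{eq:U} gives $|\nabla U|\le\frac18$. So $|\nabla\Phi|\le\frac38$ on the parabolic boundary of $\{|x|\ge24\}\times[-\frac12,t_1]$. By \eqref{eq:Boch} and comparison with the equation $f'=f^3$, we get $|\nabla\Phi|\le\frac12$ in this region. Thus $|\nabla\Phi|\le|\nabla U|+\frac12$ up to time $t_1$. By continuity $t_1=-\frac14\theta^2$, and $(i)$ holds.

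\textbf{Step 3: Modulation.} Fix $\theta\le\frac18$ with $C_1C_0\theta^{2/3}\le\frac14$. It suffices to prove $(ii)$, with a fixed constant, along a subsequence of any sequence of trapped solutions with $\rho\to0$.

By \eqref{eq:Xi} and \eqref{eq:diff}, a subsequence of $\Xi/\delta$ converges locally in $\{x\ne0\}$, together with its gradient, to a limit $\Xi_\infty$. Since $\Xi\cdot(\Phi+U)=0$, this limit solves \eqref{eq:Jac}. By \eqref{eq:C0} and Lemma \ref{lem:Jac}, there is $Y$ in a fixed bounded subset of $\mathcal Y$ with $\|\Xi_\infty(t)-Y(t)\|_t\le\frac14$ at $t=-\theta^2$. Take $g_\rho$ from Lemma \ref{lem:sym} at this time, and set $g=-\delta g_\rho$. Then $|g|\le C\delta\eps^{-3}\le C\eps^8$.

Taylor's formula and \eqref{eq:U} give
$$|S_gU-U-L_gU|\lesssim|g|^2\eps^{-4}(1+|x|)^2\lesssim\delta\eps(1+|x|)^2.$$
Since $|g|\ll\eps$, \eqref{eq:Xi} and dominated convergence give $S_g\Xi/\delta\to\Xi_\infty$ in $\|\cdot\|_t$. Hence
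$$\delta^{-1}\|(S_g\Phi-U)(t)\|_t\to\|\Xi_\infty(t)-Y(t)\|_t\le\tfrac14\qquad\text{at }t=-\theta^2.$$
This is the first trapping condition at scale $\theta\rho$.

For the second condition, let $-\theta^2\le t\le-\frac12\theta^2$. By \eqref{eq:U}, $|\nabla S_gU-\nabla U|\lesssim|g|\eps^{-3}=o(1)$ for $|x|\le1/\eps$, and both gradients are $o(1)$ for $|x|\ge1/\eps$. Therefore
\begin{equation}\label{eq:gradg}
|\nabla S_g\Phi|\le|\nabla S_gU|+\tfrac12+o(1)\le|\nabla U|+1.
\end{equation}
Rescaling by $\theta$ turns the constant $1$ into $\theta\le\frac14$.
\end{proof}

\subsection{Proof of Theorem \ref{th:3}.}
Let $\rho_n=\theta^n\rho_0$, $\eps_n=1/|\log\rho_n|$ and $\delta_n=2^{-n}\eps_0^{11}$. After decreasing $\rho_0$, we have $(\eps_{n+1}/\eps_n)^{11}\ge\frac12$. Then $\delta_n\le\eps_n^{11}$, and $\delta_n\eps_n^{-3}$ decreases geometrically.

By continuous dependence, $\Phi$ is $(\rho_0,\delta_0)$-trapped if its datum is close enough to that of $U$. Iterating Proposition \ref{prop:boot}, we obtain $(\rho_n,\delta_n)$-trapped solutions $\Phi_{(n)}$. Each $\Phi_{(n+1)}$ is the image of $\Phi_{(n)}$ under a symmetry with
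$$|A|+|\nu|+|a|/\rho_n+|\tau|/\rho_n^2\lesssim\delta_n\eps_n^{-3}.$$
The compositions of these symmetries converge. Let $\hat\Phi$ be the image of $\Phi$ under the limit. Then $\hat\Phi^{\rho_n}=S_{g_n}\Phi_{(n)}^{\rho_n}$ with $|g_n|\lesssim\delta_n\eps_n^{-3}$.

We use \eqref{eq:Xi} and \eqref{eq:U} on the time intervals $[-\frac12\rho_n^2,-\frac12\rho_{n+1}^2]$, arguing as for \eqref{eq:gradg}. This shows that $\hat\Phi$ exists up to time $0$. Since $\delta_n\eps_n^{-6}\lesssim\rho_n^{2\sigma}$ for some $\sigma>0$, it also shows that, for every $K$ and for $t$ near $0$,
\begin{gather}
\sup_{|x|\le K\sqrt{-t}}\Big(|\hat\Phi-U|+\sqrt{-t}\,|\nabla\hat\Phi-\nabla U|\Big)\le C_K|t|^\sigma,\label{eq:fin1}\\
|\nabla\hat\Phi|\le|\nabla U|+\rho_n^{-1}\quad\text{on }\R^7\times[-\tfrac12\rho_n^2,-\tfrac12\rho_{n+1}^2].\label{eq:fin2}
\end{gather}
Now $|\nabla U(0,t)|=\sqrt7\,\p_ru(0,t)$ is of order $|\log|t||/\sqrt{-t}$. So $\hat\Phi$ blows up at $(0,0)$, and it inherits from $U$ the law \eqref{eq:law}, the profile $\Qb$ and the asymptotics of the Lipschitz norm. Undoing the symmetry moves the singular point, rotates the profile and changes $s_*$.

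It remains to exclude other blowup points. Let $n$ be large and $t_0=-\frac12\rho_{n+1}^2$. In the region $\{|x|\ge20\sqrt{-t},\ t_0\le t<0\}$, consider
$$B_1=\frac6{|x|}+\frac{1200\,t}{|x|^3},\qquad B_0=\Big(\frac{\rho_n^2}4-8(t-t_0)\Big)^{-1/2}.$$
In this region $3/|x|\le B_1\le6/|x|$ and $(\p_t-\Delta)B_1\ge1200|x|^{-3}\ge4B_1^3$. We also have $B_0'=4B_0^3$, and $B_0$ is bounded up to $t=0$ because $\theta\le\frac18$. Hence $B_0+B_1$ is a supersolution of \eqref{eq:Boch}. By \eqref{eq:U}, \eqref{eq:fin1} and \eqref{eq:fin2}, it dominates $|\nabla\hat\Phi|$ on the parabolic boundary. Therefore $|\nabla\hat\Phi|\le6/|x|+C$ in the whole region, and the origin is the only blowup point.\qed

\appendix
\section{Proof of Lemma \ref{lem:Green}.}\label{app}

Let $\mathsf M$ and $\mathsf U$ be the confluent hypergeometric functions of Kummer and Tricomi \cite[Chapter 13]{DLMF}. For complex $\zeta$ with $0<|\zeta|\le\frac14$, set
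$$\Psi_\zeta(y)=\frac{\Gamma(\zeta-1)}{2\sqrt\pi}\,y^{-2}\,\mathsf U\Big(\zeta-1,\frac32,\frac{y^2}4\Big).$$
Kummer's equation gives $\As\Psi_\zeta=\zeta\Psi_\zeta$. Both $\Psi_\zeta$ and $\Psi_\zeta'$ grow at most polynomially, uniformly on $|\zeta|=\frac14$. The connection formula reads
$$y^3\Psi_\zeta=\mathsf M\Big(\zeta-\frac32,\frac12,\frac{y^2}4\Big)-\frac{\Gamma(\zeta-1)}{\Gamma(\zeta-\frac32)}\,y\,\mathsf M\Big(\zeta-1,\frac32,\frac{y^2}4\Big).$$
Since $\As\phi_1=0$, Green's identity gives
$$\zeta\ip{\Psi_\zeta}{\phi_1}=\lim_{y\to0}y^6\big(\Psi_\zeta\phi_1'-\Psi_\zeta'\phi_1\big)=1.$$
We have $\mathsf U(-1,\frac32,x)=x-\frac32$. So $\Psi_\zeta$ has a simple pole at $\zeta=0$, with residue $\frac3{4\sqrt\pi}\phi_1=\phi_1/\|\phi_1\|^2$.

We define $\Psi$ as the constant term of the Laurent series of $\Psi_\zeta$. The identities above give $\As\Psi=\phi_1/\|\phi_1\|^2$ and $\ip\Psi{\phi_1}=0$. Cauchy's formula gives the smoothness and growth properties, and $y^3\Psi=1+py+O(y^2)$, where $p$ is the constant term of
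$$-\frac{\Gamma(\zeta-1)}{\Gamma(\zeta-\frac32)}=\frac3{4\sqrt\pi}\Big(\frac1\zeta+\frac{\Gamma'}\Gamma(2)-\frac{\Gamma'}\Gamma\big(-\tfrac32\big)+O(\zeta)\Big).$$
With $\gamma_E$ denoting Euler's constant, $\frac{\Gamma'}\Gamma(2)=1-\gamma_E$ and $\frac{\Gamma'}\Gamma(-\frac32)=\frac83-\gamma_E-2\log2$. Hence $p=(6\log2-5)/(4\sqrt\pi)$.\qed

\begin{thebibliography}{99}
\bibitem{AA} W. K. Allard, F. J. Almgren, On the radial behavior of minimal surfaces and the uniqueness of their tangent cones, Ann. of Math. 113 (1981).
\bibitem{An} S. Angenent, The zero set of a solution of a parabolic equation, J. Reine Angew. Math. 390 (1988).
\bibitem{AKS} J. Angerer, S. Kistner, B. Sch\"orkhuber, Existence of a stable shrinker for the corotational harmonic map heat flow in higher space dimensions, arXiv:2607.27072.
\bibitem{Bi} P. Biernat, Non-self-similar blow-up in the heat flow for harmonic maps in higher dimensions, Nonlinearity 28 (2015).
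\bibitem{BDS} P. Biernat, R. Donninger, B. Sch\"orkhuber, Stable self-similar blowup in the supercritical heat flow of harmonic maps, Calc. Var. PDE 56 (2017).
\bibitem{BS1} P. Biernat, Y. Seki, Type II blow-up mechanism for supercritical harmonic map heat flow, Int. Math. Res. Not. (2019).
\bibitem{BS2} P. Biernat, Y. Seki, Transition of blow-up mechanisms in $k$-equivariant harmonic map heat flow, Nonlinearity 33 (2020).
\bibitem{BW} P. Bizo\'n, A. Wasserman, Nonexistence of shrinkers for the harmonic map flow in higher dimensions, Int. Math. Res. Not. (2015).
\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, Mean curvature flow with generic initial data, Invent. Math. 237 (2024).
\bibitem{Co} C. Collot, Nonradial type II blow up for the energy-supercritical semilinear heat equation, Anal. PDE 10 (2017).
\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).
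\bibitem{ES} J. Eells, J. H. Sampson, Harmonic mappings of Riemannian manifolds, Amer. J. Math. 86 (1964).
\bibitem{Fan} H. Fan, Existence of the self-similar solutions in the heat flow of harmonic maps, Sci. China Ser. A 42 (1999).
\bibitem{Gh} T. Ghoul, Stable type II blowup for the 7 dimensional 1-corotational energy supercritical harmonic map heat flow, arXiv:1710.09293.
\bibitem{GIN} T. Ghoul, S. Ibrahim, V. T. Nguyen, On the stability of type II blowup for the 1-corotational energy-supercritical harmonic heat flow, Anal. PDE 12 (2019).
\bibitem{HS} R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities, J. Reine Angew. Math. 362 (1985).
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris 319 (1994).
\bibitem{JK} W. J\"ager, H. Kaul, Uniqueness and stability of harmonic maps and their Jacobi fields, Manuscripta Math. 28 (1979).
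\bibitem{JeK} U. Jeong, T. Kim, Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6, arXiv:2609.27683.
\bibitem{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem{Ma} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity, Contemp. Math. 446 (2007).
\bibitem{MM} H. Matano, F. Merle, Threshold and generic type I behaviors for a supercritical nonlinear heat equation, J. Funct. Anal. 261 (2011).
\bibitem{Mi} N. Mizoguchi, Blow-up rate of type II and the braid group theory, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{DLMF} F. W. J. Olver et al. (eds.), NIST Handbook of Mathematical Functions, Cambridge University Press, 2010.
\bibitem{PY} P. Pol\'a\v cik, E. Yanagida, On bounded and unbounded global solutions of a supercritical semilinear heat equation, Math. Ann. 327 (2003).
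\bibitem{Po} C.-C. Poon, Unique continuation for parabolic equations, Comm. PDE 21 (1996).
\bibitem{RS} P. Rapha\"el, R. Schweyer, Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow, Anal. PDE 7 (2014).
\bibitem{Sm} R. T. Smith, The second variation formula for harmonic mappings, Proc. Amer. Math. Soc. 47 (1975).
\bibitem{St} M. Struwe, On the evolution of harmonic maps in higher dimensions, J. Differential Geom. 28 (1988).
\end{thebibliography}

\end{document}
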